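\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=0.95in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\cD}{\mathcal D}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

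\title{Rational Gersten injectivity fails in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we give an explicit complete two-dimensional regular local
ring $A$ of mixed characteristic $(0,p)$ such that the kernel of
$K_n(A)\to K_n(\Frac A)$ has infinite rank for every $n\ge3$. Gersten's
conjecture is therefore false even with rational coefficients. For the same
ring, injectivity fails with $\Z/p^r$-coefficients in every degree $n\ge2$,
provided that $p^r>2$. We also obtain counterexamples to Gersten injectivity for
Milnor $K$-theory in all degrees $n\ge3$. The classes of infinite order come
from number fields and are detected by the Borel regulator.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Put $K(R;\Z/m):=K(R)\wedge\mathbf S/m$, where $\mathbf S/m$ is the Moore
spectrum, and write $G_\Q:=G\otimes\Q$ for an abelian group $G$. If $A$ is a
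regular local ring with fraction field $F$, set
\[
 J_n(A):=\ker\bigl(K_n(A)\to K_n(F)\bigr),\qquad
 J_n(A;\Z/m):=\ker\bigl(K_n(A;\Z/m)\to K_n(F;\Z/m)\bigr).
\]
Gersten's conjecture predicts that $J_n(A)=0$, and its rational form predicts
that $J_n(A)$ is a torsion group. We disprove the rational form.

\begin{theorem}\label{thm:main}
Let $p$ be a prime, let $e\ge3$, and let $V$ be the $p$-adic completion of
$\Z[t,s_1,\dots,s_e]_{(p)}$. Put $N:=\max(4,p-1)$ and
\[
 f(y):=\begin{cases}y^N+p&\text{if $p$ is odd},\\ y^2+2y+2&\text{if $p=2$},\end{cases}
 \qquad h:=f(y)+x^{N-1}y+tx^N .
\]
Then
\begin{equation}\label{eq:A}
 A:=V\llbracket x,y\rrbracket/(h)
\end{equation}
is a complete ramified regular local ring of dimension two, and the following
assertions hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $J_n(A)$ has infinite rank for every $n\ge3$. If $A_0$ is the
local ring of $\Z[t,s_1,\dots,s_e,x,y]/(h)$ at $(p,x,y)$, then $J_n(A_0)$
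contains an element of infinite order for every $n\ge3$.
\item One has $J_n(A;\Z/m)\ne0$ for every $n\ge2$ and every power $m>2$ of $p$.
\item The map of Milnor $K$-groups $K_n^M(A)_\Q\to K_n^M(\Frac A)_\Q$ is not
injective for $3\le n\le e+3$.
\end{enumerate}
\end{theorem}

The residue field of \eqref{eq:A} is imperfect. In dimension three and in odd
degrees, the residue field can be $\F_p$ and the singularity of the special
fibre can be a quadratic cone.

\begin{theorem}\label{thm:cone}
For every prime $p$ and every odd $n\ge3$, the group
$J_n\bigl(\Z_p\llbracket x,y,z\rrbracket/(p+y^2-xz)\bigr)$ has infinite rank.
\end{theorem}

One further example, with $\Z/2$-coefficients, completes the list of degrees in
which injectivity can fail.

\begin{corollary}\label{cor:range}
Fix a prime $p$, a power $m>1$ of $p$, and integers $d\ge2$ and $n\ge0$. Among
the regular local rings $A$ of dimension $d$ and mixed characteristic $(0,p)$,
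\begin{enumerate}[label=\textup{(\roman*)}]
\item there is one with $J_n(A)\ne0$ if and only if there is one with
$J_n(A)_\Q\ne0$, if and only if $n\ge3$;
\item there is one with $J_n(A;\Z/m)\ne0$ if and only if $n\ge2$ and
$(n,m)\ne(2,2)$.
\end{enumerate}
\end{corollary}

The vanishing statements for $n=2$ in this corollary rest on a recent preprint
of Li \cite[Thm.~3.1]{Li}, which extends van der Kallen's injectivity theorem
in dimension two \cite{vdK}. None of our counterexamples depends on it.

The first counterexample is due to Feld \cite[Thm.~1.1]{Feld}, who proved that
$J_2(A;\Z/3)\ne0$ for $A=\Z_3\llbracket x,y\rrbracket/(3+x^2-y^3)$ and its
analogues over other Cohen rings. He proposed, without proof, an example in
degree $p-1$ for each odd $p$. Two preprints of OpenAI then disproved the
integral conjecture, in degree five \cite{OAI5} and in degree three
\cite{OAI3}, for two rings of residue characteristic $5$. Their classes are
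detected modulo $5$. Both preprints leave the order of these classes
undetermined, and \cite{OAI5} explicitly leaves the rational conjecture open.
Theorem~\ref{thm:main} settles that question and removes the restrictions on the
prime and on the degree. Part (c) shows that Kerz's injectivity theorem for
Milnor $K$-theory \cite{Kerz} does not extend to mixed characteristic.

All these rings are ramified and have dimension at least two. They lie outside
the scope of the positive results of Quillen and Panin in equal characteristic
\cite{Quillen,Panin}, of Gillet for discrete valuation rings \cite{Gillet86},
of Gillet--Levine for smooth algebras over them \cite{GL}, and of Skalit for
unramified rings \cite{Skalit}. We prove nothing about the integral conjecture
for discrete valuation rings or for unramified rings.

We follow Feld in pushing a class forward from a divisor, here $x=0$, which
splits into conjugate components after an extension of scalars. Testing such a
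class in the Picard group of a curve with good reduction, after removing Bott
factors, is the method of \cite{OAI5}. Two ingredients are added here. First,
the parameter $t$ makes the components independent in a \emph{free} quotient of
the Picard group, up to the one obvious relation, and this persists over all
algebraic extensions of the constants. The components therefore have nontrivial
classes in rational Betti cohomology. Second, we push forward Borel's classes
in $K_{2j-1}$ of a number field. The regulator of the resulting class is a
linear combination of these Betti classes, taken modulo a step of the Hodge
filtration, and that step is zero as soon as $j\ge2$.

\section{Detection of products with Bott and Borel classes}\label{sec:detection}

We write $\{u_1,\dots,u_q\}\in K_q(R)$ for the product of the classes of units
$u_1,\dots,u_q$, with value $1$ when $q=0$. Signs denoted by $\pm$ depend only
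on the degrees involved.

Let $m$ be a prime power. If $m>2$, let $\zeta$ be a primitive $m$-th root of
unity and choose $\beta\in K_2(\Z[\zeta];\Z/m)$ with Bockstein
$\zeta\in K_1(\Z[\zeta])$. Let $\beta_j\in K_{2j}(\Z[\zeta];\Z/m)$ be its $j$-th
power, with $\beta_0=1$. We use a unital pairing on $\mathbf S/m$ and a fixed
bracketing, so associativity is not needed. If $m=2$, let $\zeta:=\sqrt{-1}$ and
let $\beta_j$ be the reduction of the class just defined for $m=4$.

In all cases $m\beta_j=0$. For $m>2$ this holds because $m$ annihilates
$\mathbf S/m$. For $m=2$, multiplication by $2$ on $\mathbf S/2$ factors through
the Hopf map, which acts on $K$-theory as $\{-1\}=2\{\zeta\}$. If $\Omega$ is an
algebraically closed field of characteristic zero, Suslin's theorem
\cite[\S VI.1]{Weibel} gives
\begin{equation}\label{eq:suslin}
 K_{2j}(\Omega;\Z/m)=(\Z/m)\,\beta_j,\qquad K_{2j+1}(\Omega;\Z/m)=0
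 \qquad(j\ge0).
\end{equation}

The next lemma is a known consequence of the norm residue theorem; compare
\cite[\S VI.4]{Weibel}. We include the argument in order to cover small $m$.

\begin{lemma}\label{lem:field}
Let $E$ be a field containing $\Q(\zeta)$. For every $n\ge0$ the map
\[
 \bigoplus_{0\le 2j\le n}K^M_{n-2j}(E)/m\longrightarrow K_n(E;\Z/m),\qquad
 (x_j)\longmapsto\sum_jx_j\beta_j,
\]
is bijective.
\end{lemma}

\begin{proof}
The motivic spectral sequence filters $K_n(E;\Z/m)$ with weight-$w$ piece a
subquotient of $H^{2w-n}(E,\Z/m(w))$, and it is a module over the integral
spectral sequence \cite{FS}. By \cite{Voevodsky}, the group $H^i(E,\Z/m(w))$ is
$H^i_\et(E,\mu_m^{\otimes w})$ if $0\le i\le w$ and is zero otherwise. Thus the
weights that occur are $w=n-j$ with $0\le2j\le n$.

The lowest weight in degree $2j$ is $j$, so $\beta_j$ has an edge image
$\tau_j\in H^0(E,\mu_m^{\otimes j})$. Over an algebraic closure of $E$ this edge
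map is bijective. By \eqref{eq:suslin}, $\tau_j$ therefore trivializes
$\mu_m^{\otimes j}$. The norm residue isomorphism now shows that
$x\mapsto x\smile\tau_j$ identifies $K^M_{n-2j}(E)/m$ with
$H^{n-2j}(E,\Z/m(n-j))$. The class $x\smile\tau_j$ is a permanent cycle, being
represented by $x\beta_j$. Hence all differentials vanish, and the map of the
lemma is bijective on the graded pieces of a finite filtration.
\end{proof}

Let $T$ be a Dedekind domain containing $\Q$, and put
$Z_q(T):=\bigoplus_vK_q^M(\kappa(v))$, where $v$ runs over the closed points. An
element $\fz\in Z_q(T)$ has two classes,
\[
 [\fz]\in K_q(T),\qquad
 \cl_m(\fz)\in H^{q+2}_\et\bigl(T,\mu_m^{\otimes(q+1)}\bigr).
\]
The first is the sum of the transfers of its components. The second is the sum
of the Gysin images of their Galois symbols.

\begin{lemma}\label{lem:curve}
Let $\fz\in Z_q(T)$, and suppose that $[\fz]\notin mK_q(T)$.
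\begin{enumerate}[label=\textup{(\roman*)}]
\item The class $\cl_m(\fz)$ is nonzero.
\item If $T$ contains $\Q(\zeta)$, then $[\fz]\beta_j\ne0$ in
$K_{q+2j}(T;\Z/m)$ for every $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E:=\Frac T$, and let $\partial\colon K^M_{q+1}(E)\to Z_q(T)$ be the tame
symbol. Up to sign, it is compatible with the boundary maps of the localization
sequences in $K$-theory and in \'etale cohomology. In particular
$[\partial x]=0$ for all $x$, so the hypothesis gives
\begin{equation}\label{eq:notresidue}
 \fz\notin\partial K^M_{q+1}(E)+mZ_q(T).
\end{equation}
The \'etale localization sequence contains
\[
 H^{q+1}_\et\bigl(E,\mu_m^{\otimes(q+1)}\bigr)\longrightarrow
 \bigoplus_vH^q_\et\bigl(\kappa(v),\mu_m^{\otimes q}\bigr)\longrightarrow
 H^{q+2}_\et\bigl(T,\mu_m^{\otimes(q+1)}\bigr).
\]
By the norm residue theorem its first arrow is $\pm\partial$ modulo $m$. So
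\eqref{eq:notresidue} implies (i).

Suppose that $[\fz]\beta_j=0$. By the projection formula and localization, the
family $(\fz_v\beta_j)_v$ is the boundary of some
$\eta\in K_{q+2j+1}(E;\Z/m)$. Write $\eta=\sum_ix_i\beta_i$ as in
Lemma~\ref{lem:field}. The classes $\beta_i$ are defined on $T$, so the boundary
of $\eta$ at $v$ is $\sum_i\pm(\partial_vx_i)\beta_i$. Lemma~\ref{lem:field} for
the fields $\kappa(v)$ gives $\fz\equiv\pm\partial x_j$ modulo $m$. This
contradicts \eqref{eq:notresidue}.
\end{proof}

For rational coefficients we use real Deligne--Beilinson cohomology of a smooth
affine complex variety $U$. We need the following four facts.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item There is an exact sequence
\[
 H^k(U,\R(i))\oplus F^iH^k(U,\C)\longrightarrow H^k(U,\C)
 \xrightarrow{\ \delta\ }H^{k+1}_\cD(U,\R(i)).
\]
One has $\delta(c)\smile x=\pm\delta(c\smile x_B)$, where $x_B$ is the Betti
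image of $x$ \cite[\S\S2--3]{EV}.
\item One has $F^iH^k(U,\C)=0$ for $i>k$ \cite[\S3.2]{Deligne}.
\item There is a natural multiplicative Chern character with components
$\ch_i\colon K_n(U)\to H_\cD^{2i-n}(U,\R(i))$. For $n,i\ge1$, the component
$\ch_i$ is a nonzero rational multiple of the Chern class $c_i$. The latter is
the composite of the Hurewicz map with a homomorphism on
$H_n(\GL(\mathcal O(U)),\Q)$ defined by the universal $i$-th Chern class
\cite{Gillet81,Beilinson}, \cite[\S4]{Schneider}. This homomorphism kills the
image of $H_n(\GL_{i-1}(\mathcal O(U)),\Q)$, because a bundle of rank $i-1$ has
$c_i=0$.
\item Let $j\ge2$. On $K_{2j-1}(\C)$ the only nonzero component of $\ch$ is the
regulator $r=\ch_j$, with values in $\C/\R(j)=\R(j-1)$. An element
$b\in K_{2j-1}(\Qb)$ is torsion if $r(\iota b)=0$ for all
$\iota\colon\Qb\to\C$. For a number field $M$ with $r_1$ real and $r_2$ complex
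places, $K_{2j-1}(M)$ has rank $r_2$ if $j$ is even and $r_1+r_2$ if $j$ is odd
\cite{Borel,Burgos}.
\end{enumerate}

\begin{lemma}\label{lem:borel}
Let $T$ be a filtered colimit of smooth $\Qb$-algebras. Let $u_1,\dots,u_q$ be
units of $T$, and let $(\mathcal L_\theta)_{\theta\in\Theta}$ be a finite family
of line bundles. Put
\[
 \xi_\theta:=\{u_1,\dots,u_q\}(1-[\mathcal L_\theta])\in K_q(T),\qquad
 \gamma_\theta:=(u_1)\smile\dots\smile(u_q)\smile c_1(\mathcal L_\theta),
\]
where $(u)$ is the Kummer class of $u$. Assume the following.
\begin{itemize}
\item[$(*)$] For every nonconstant family $(n_\theta)\in\Z^\Theta$ there is a
prime $\ell$ such that $\sum n_\theta\gamma_\theta\ne0$ in
$H^{q+2}_\et(T,\mu_\ell^{\otimes(q+1)})$.
\end{itemize}
Let $j\ge2$, $n:=2j-1+q$ and $b_\theta\in K_{2j-1}(\Qb)$, and put
$a:=\sum b_\theta\xi_\theta\in K_n(T)$. Suppose that $a$ is torsion or, more
generally, that its Hurewicz image in $H_n(\GL(T),\Q)$ comes from
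$H_n(\GL_{q+j}(T),\Q)$. Then all the $b_\theta$ have the same image in
$K_{2j-1}(\Qb)_\Q$.
\end{lemma}

\begin{proof}
Both $K$-theory and group homology commute with filtered colimits. Hence there
is a smooth $\Qb$-algebra $R$ mapping to $T$ over which the units and line
bundles are defined and the hypothesis on $a$ holds. Fix
$\iota\colon\Qb\to\C$ and put $U:=\Spec(R\otimes_\iota\C)$. The formula for
$\gamma_\theta$ also defines a Betti class
$\gamma_\theta^B\in H^{q+2}(U,\Z(q+1))$.

Put $i:=q+j+1$. By (D3) we have $\ch_i(a)=0$ on $U$. The class $\xi_\theta$ is a
product of $q+1$ factors with $\ch_0=0$. So $\ch_{q+1}(\xi_\theta)$ is the
product of their first Chern classes, and its Betti image is
$\pm\gamma_\theta^B$. Multiplicativity, (D4) and (D1) give
\[
 0=\ch_i(a)=\sum_\theta\ch_j(\iota b_\theta)\smile\ch_{q+1}(\xi_\theta)
 =\pm\,\delta\Bigl(\sum_\theta r(\iota b_\theta)\,\gamma_\theta^B\Bigr)
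 \quad\text{in }H_\cD^{q+3}(U,\R(i)).
\]
Since $j\ge2$, we have $i>q+2$, and so $F^iH^{q+2}(U,\C)=0$ by (D2). The kernel
of $\delta$ is therefore $H^{q+2}(U,\R(i))$. The argument of $\delta$ lies in the
complementary subspace $H^{q+2}(U,\R(i-1))$. It follows that
\begin{equation}\label{eq:relation}
 \sum_\theta r(\iota b_\theta)\,\gamma_\theta^B=0 .
\end{equation}

The real linear relations among the integral classes $\gamma^B_\theta$ are
spanned by rational ones. If the family $(r(\iota b_\theta))_\theta$ were
nonconstant, \eqref{eq:relation} would thus yield a nonconstant
$(n_\theta)\in\Z^\Theta$ with $\sum n_\theta\gamma_\theta^B$ torsion. After
multiplying by an integer we may assume that this sum is zero. For every prime
$\ell$, Artin's comparison theorem and invariance under extension of
algebraically closed fields then give $\sum n_\theta\gamma_\theta=0$ in
$H^{q+2}_\et(R,\mu_\ell^{\otimes(q+1)})$. Pulling back to $T$ contradicts $(*)$.

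Hence $r(\iota(b_\theta-b_{\theta'}))=0$ for all $\theta,\theta'$ and all
$\iota$. We conclude by (D4).
\end{proof}

\section{The rescaled surface}\label{sec:surface}

We use the notation of Theorem~\ref{thm:main}. Note that $p\nmid N$ and
$(p-1)\mid N$ when $p$ is odd. Fix $\Qb\subset\Qb_p$ and a root $\alpha\in\Qb$ of
$f$. Define
\[
 (\varphi,\psi):=\begin{cases}(Y^N-1,\ Y)&\text{if $p$ is odd},\\
 (Y^2-Y,\ 1+\alpha Y)&\text{if $p=2$}.\end{cases}
\]
Then $f(\alpha\psi(Y))=\alpha^N\varphi(Y)$. For odd $p$ this follows from
$\alpha^N=-p$, and for $p=2$ from $f'(\alpha)=2\alpha+2=-\alpha^2$. Consequently
\begin{equation}\label{eq:rescale}
 h\bigl(\alpha X,\alpha\psi(Y)\bigr)=\alpha^NH,\qquad
 H:=\varphi(Y)+X^{N-1}\psi(Y)+tX^N .
\end{equation}
Let $\Theta$ be the set of roots of $\varphi$. They have distinct reductions in
characteristic $p$, and $\theta\mapsto\alpha\psi(\theta)$ is a bijection from
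$\Theta$ to the set of roots of $f$. Let
\[
 \Lambda:=\Z^\Theta/\Z\,(1,\dots,1),
\]
and let $\epsilon_\theta\in\Lambda$ be the images of the basis vectors. An
element $\sum n_\theta\epsilon_\theta$ lies in $m\Lambda$ exactly when all the
$n_\theta$ are congruent modulo $m$.

Throughout, $L\subset\Qb_p$ is a finite extension of $\Q_p$ containing the roots
of $f$. We denote its ring of integers by $O_L$, a uniformizer by $\varpi$, and
its residue field by $k$. A bar denotes reduction modulo $\varpi$.

\begin{lemma}\label{lem:pic}
The ring $C:=k(t)[X,Y]/(\bar H)$ is a smooth $k(t)$-algebra and a domain. There
is an isomorphism $\Pic(C)\simeq\Lambda$ sending the class of the point
$(0,\bar\theta)$ to $\epsilon_\theta$.
\end{lemma}

\begin{proof}
Put $S:=k[t,X,Y]/(\bar H)$. The polynomial $\bar H$ has degree one in $t$, and
its two coefficients are coprime, so $S$ is a domain. It is smooth over $k$:
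where $X\ne0$ we have $\partial\bar H/\partial t\ne0$, and where $X=0$ we have
$\partial\bar H/\partial Y=\bar\varphi'(Y)\ne0$.

The ring $S[1/X]=k[X^{\pm1},Y]$ is factorial, with unit group
$k^\times X^\Z$. The quotient $S/X=k[t,Y]/(\bar\varphi)$ is reduced, and its
spectrum is the disjoint union of the lines $X=Y-\bar\theta=0$. The class group
of $S$ is therefore generated by these lines, with the single relation that
their sum is zero. That is, $\Pic(S)\simeq\Lambda$.

We claim that, for every $c\in\overline\F_p$, the polynomial $\bar H_c$ obtained
by setting $t=c$ is irreducible over $\overline\F_p$.

If $p=2$, then $\bar H_c=Y^2+Y+X^3+cX^4$. A factorization would give a
polynomial $u(X)$ of degree at most two with $u^2+u=X^3+cX^4$. This is
impossible, since $u^2+u$ has no term in $X^3$.

If $p$ is odd, then $X\nmid\bar H_c$, and the substitution $Y=wX$ turns
$\bar H_c$ into $X^N(w^N+w+c)-1$. By Kummer theory, it suffices to show that
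$w^N+w+c$ is not of the form $u(w)^\ell$ with $\ell$ a prime divisor of $N$. We
may take $u$ monic, and clearly $u\ne w^{N/\ell}$. Let $aw^{N/\ell-i}$ be the
second nonzero term of $u$, so that $1\le i\le N/\ell$. Since $\ell\ne p$, the
second nonzero term of $u^\ell$ is $\ell aw^{N-i}$. But $N-i\ge N/2\ge2$, a
contradiction. This proves the claim.

Thus every monic irreducible $g\in k[t]$ generates a prime ideal of $S$. The
prime divisors removed in passing from $S$ to its localization $C$ are therefore
principal, and $\Pic(C)=\Pic(S)$. Finally, the generic fibre of
$\Spec S\to\Spec k[t]$ is smooth. Indeed $\partial\bar H/\partial Y\neq0$
everywhere if $p=2$. If $p$ is odd, Euler's identity gives
$X\,\partial\bar H/\partial X+Y\,\partial\bar H/\partial Y=N\ne0$ on $S$.
\end{proof}

The ring $V_L:=V\otimes_{\Z_p}O_L$ is a complete discrete valuation ring with
uniformizer $\varpi$ and residue field $k(t,s_1,\dots,s_e)$. Let
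$V_L\langle X,Y\rangle$ be the $\varpi$-adic completion of $V_L[X,Y]$, and set
\[
 B_L:=V_L\langle X,Y\rangle/(H),\qquad T_L:=B_L[1/p],\qquad
 P_\theta:=(X,Y-\theta).
\]
For $0\le q\le e$ put
\begin{equation}\label{eq:xi}
 \xi_\theta:=\{s_1,\dots,s_q\}\,[T_L/P_\theta]\in K_q(T_L).
\end{equation}

\begin{proposition}\label{prop:geometry}
The ring $T_L$ is a Dedekind domain in which $X\ne0$, and
$T_L/X=\prod_\theta T_L/P_\theta$ with $T_L/P_\theta=\Frac V_L$. For
$0\le q\le e$ there is a homomorphism
\[
 \lambda\colon K_q(T_L)\longrightarrow\Lambda\qquad\text{with}\qquad
 \lambda(\xi_\theta)=\epsilon_\theta\quad(\theta\in\Theta).
\]
\end{proposition}

\begin{proof}
For $0\le i\le e$ put $C_i:=C\otimes_{k(t)}k(t,s_1,\dots,s_i)$. By
Lemma~\ref{lem:pic}, this is a regular domain of dimension one. The ring $B_L$
is noetherian and $\varpi$-adically complete, with $B_L/\varpi=C_e$. Since
$\bar H\ne0$, the element $\varpi$ is a nonzerodivisor in $B_L$. It lies in every
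maximal ideal, so $B_L$ is regular of dimension two. It is a domain because
$C_e$ is one. Hence $T_L$ is a regular domain of dimension at most one. The
roots of $\varphi$ are distinct modulo $\varpi$, so
\[
 B_L/X=V_L\langle Y\rangle/(\varphi)=\prod_\theta B_L/P_\theta,\qquad
 B_L/P_\theta=V_L .
\]
Moreover $X\ne0$ in $C_e$, hence in $T_L$. This proves the first sentence.

Let $R$ be a regular noetherian ring and $u\in R$ a nonzerodivisor with $R/u$
regular. The localization boundary
$\partial_u\colon K_{i+1}(R[1/u])\to K_i(R/u)$ is $K_*(R)$-linear and sends
$\{u\}$ to $\pm1$. Therefore
\begin{equation}\label{eq:boundary}
 \partial_u\bigl(\gamma\cdot\{u\}\bigr)=\pm\gamma|_{R/u}
 \qquad\text{for }\gamma\in K_i(R).
\end{equation}
We apply this to $(R,u)=(B_L,\varpi)$, and then, for $i=e,\dots,1$, to
\[
 R=C\otimes_{k(t)}k(t,s_1,\dots,s_{i-1})[s_i]_{(s_i)},\qquad u=s_i .
\]
In the latter case $R[1/u]=C_i$ and $R/u=C_{i-1}$. Consider the composite
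\[
 K_q(T_L)\xrightarrow{\ \cdot\{s_{q+1},\dots,s_e,\varpi\}\ }K_{e+1}(T_L)
 \xrightarrow{\partial_\varpi}K_e(C_e)\xrightarrow{\partial_{s_e}}\cdots
 \xrightarrow{\partial_{s_1}}K_0(C)\xrightarrow{\det}\Pic(C)\simeq\Lambda .
\]
The module $B_L/P_\theta$ has no $\varpi$-torsion, so its class in $K_0(B_L)$
restricts to the class of the point $(0,\bar\theta)$ in $K_0(C_e)$. That class
is pulled back from $C$. By \eqref{eq:boundary}, the composite sends $\xi_\theta$
to $\pm\epsilon_\theta$, with a sign independent of $\theta$. We take $\lambda$
to be this composite or its negative.
\end{proof}

\begin{corollary}\label{cor:star}
The ring $T:=\varinjlim_LT_L$ is a filtered colimit of smooth $\Qb$-algebras.
For $0\le q\le e$, condition $(*)$ of Lemma~\ref{lem:borel} holds for the units
$s_1,\dots,s_q$ and the line bundles $\mathcal L_\theta:=P_\theta T$.
\end{corollary}

\begin{proof}
We have $T=T_L\otimes_L\Qb_p$. By Popescu's theorem \cite[Tag~07GC]{Stacks},
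$T_L$ is ind-smooth over $L$ and $\Qb_p$ is ind-smooth over $\Qb$. So $T$ is
ind-smooth over $\Qb$.

Let $(n_\theta)$ be nonconstant, and choose a prime $\ell$ with
$\sum n_\theta\epsilon_\theta\notin\ell\Lambda$. Let $\fz\in Z_q(T_L)$ have
component $n_\theta\{s_1,\dots,s_q\}$ at $P_\theta$ and zero elsewhere. By the
projection formula, $[\fz]=\sum n_\theta\xi_\theta$ and
$\cl_\ell(\fz)=\pm\sum n_\theta\gamma_\theta$. Applying $\lambda$ shows that
$[\fz]\notin\ell K_q(T_L)$. So $\sum n_\theta\gamma_\theta$ is nonzero on $T_L$ by
Lemma~\ref{lem:curve}(i). This holds for every $L$, and \'etale cohomology
commutes with filtered colimits of rings.
\end{proof}

Since $[T_L/P_\theta]=1-[P_\theta T_L]$, the classes \eqref{eq:xi} map to the
classes $\xi_\theta$ of Lemma~\ref{lem:borel}.

\section{Construction of the generic-kernel classes}\label{sec:classes}

Let $\mathfrak n=(p,x,y)$ be the maximal ideal of $V\llbracket x,y\rrbracket$.
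Since $h\equiv p\pmod{\mathfrak n^2}$, the ring $A$ is regular of dimension two,
with maximal ideal $(x,y)$. The equation $h=0$ shows that $p\in(x,y)^2$, and
$p\neq0$ in $A$ because $h$ does not divide $p$. The ring $A_0$ has completion
$A$, so it is regular as well.

The polynomial $f$ is Eisenstein. Hence $O:=\Z_p[y]/(f)$ is a discrete valuation
ring, and so is $A/xA=V\otimes_{\Z_p}O$. Let $i\colon\Spec(A/xA)\to\Spec A$ be
the closed immersion. For $0\le q\le e$ and a class $b$ in $K_r(O)$ or in
$K_r(O;\Z/m)$, define
\[
 a_q(b):=i_*\bigl(b\cdot\{s_1,\dots,s_q\}\bigr).
\]
This class vanishes on $A[1/x]$. It therefore lies in $J_{r+q}(A)$ or in
$J_{r+q}(A;\Z/m)$.

The elements $\alpha X$ and $\alpha\psi(Y)$ are topologically nilpotent in $B_L$.
By \eqref{eq:rescale} there is a homomorphism of $V$-algebras
\[
 g\colon A\longrightarrow T_L,\qquad x\longmapsto\alpha X,\quad
 y\longmapsto\alpha\psi(Y).
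\]
Let $\sigma_\theta\colon O\to L$ be the $\Z_p$-algebra map with
$\sigma_\theta(y)=\alpha\psi(\theta)$. These are all the $\Z_p$-embeddings of $O$
in $\Qb_p$.

\begin{lemma}\label{lem:split}
With integral or finite coefficients, one has
$g^*a_q(b)=\sum_\theta\sigma_\theta(b)\,\xi_\theta$.
\end{lemma}

\begin{proof}
Since $g(x)$ is a nonzerodivisor, $\operatorname{Tor}^A_n(W,T_L)=0$ for every
$n>0$ and every projective $A/xA$-module $W$. Also
$W\otimes_AT_L=W\otimes_{A/xA}T_L/X$. By Proposition~\ref{prop:geometry}, it
follows that $g^*i_*=\sum_\theta i_{\theta*}g_\theta^*$. Here $i_\theta$ is the
inclusion of the point $P_\theta$, and $g_\theta\colon A/xA\to T_L/P_\theta$ is
induced by $g$. The map $g_\theta$ is $V$-linear and restricts to
$\sigma_\theta$ on $O$. Thus $g_\theta^*(b\cdot\{s_1,\dots,s_q\})$ is the
restriction of the class $\sigma_\theta(b)\{s_1,\dots,s_q\}$ on $T_L$. The
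projection formula gives the result.
\end{proof}

Let $M_0\subset\Q_p$ be a number field. Put
\[
 M:=M_0[y]/(f),\qquad O_M:=(M_0\cap\Z_p)[y]/(f)\subset O .
\]
The ring $O_M$ is a discrete valuation ring with fraction field $M$ and residue
field $\F_p$. The higher $K$-groups of $\F_p$ are finite, so
$K_{2j-1}(O_M)_\Q=K_{2j-1}(M)_\Q$ for $j\ge2$. Hence $a_q$ induces a linear map
\begin{equation}\label{eq:aq}
 a_q\colon K_{2j-1}(M)_\Q\longrightarrow J_{2j-1+q}(A)_\Q .
\end{equation}

\begin{proposition}\label{prop:rational}
Let $j\ge2$ and $0\le q\le e$. The kernel of \eqref{eq:aq} is contained in the
image of $K_{2j-1}(M_0)_\Q$. More generally, if $b\in K_{2j-1}(O_M)$ and the
rational Hurewicz image of $a_q(b)$ comes from the homology of $\GL_{q+j}(A)$,
then the class of $b$ lies in that image.
\end{proposition}

\begin{proof}
The maps $\sigma_\theta$ restrict to the $M_0$-embeddings $M\to\Qb$. By
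Lemma~\ref{lem:split}, the image of $a_q(b)$ in the $K$-theory of $T$ is
$\sum\sigma_\theta(b)\xi_\theta$, with $\sigma_\theta(b)\in K_{2j-1}(\Qb)$.
Corollary~\ref{cor:star} and Lemma~\ref{lem:borel} show that the
$\sigma_\theta(b)$ are all equal in $K_{2j-1}(\Qb)_\Q$. Their sum is the image of
the transfer $N_{M/M_0}(b)$. The map $K_{2j-1}(M)_\Q\to K_{2j-1}(\Qb)_\Q$ induced
by any $\sigma_\theta$ is injective, by the transfer argument. Therefore
$[M:M_0]\,b$ equals the image of $N_{M/M_0}(b)$ in $K_{2j-1}(M)_\Q$.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $m>2$ be a power of $p$, let $j\ge1$ be odd, and let $0\le q\le e$. There is
a class $b\in K_{2j}(O;\Z/m)$ with $a_q(b)\ne0$.
\end{proposition}

\begin{proof}
Put $m_0:=p$ if $p$ is odd and $m_0:=4$ if $p=2$. The ring $O$ contains a
primitive $m_0$-th root of unity $\zeta_0$. For $p=2$ take $\zeta_0=1+y$. For odd
$p$, the element $y^{N/(p-1)}$ is a $(p-1)$-th root of $-p$, and such a root
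generates $\Q_p(\mu_p)$. Choose $\beta'\in K_2(O;\Z/m_0)$ with Bockstein
$\zeta_0$. Let $b$ be the image of $\beta'^{\,j}$ under the coefficient map
induced by $\Z/m_0\hookrightarrow\Z/m$.

The field $\Q_p(\zeta_0)$ has an automorphism inverting $\zeta_0$. So there are
$\theta_1,\theta_2\in\Theta$ with
$\sigma_{\theta_2}(\zeta_0)=\sigma_{\theta_1}(\zeta_0)^{-1}$. The Bockstein
identifies $K_2(\Qb_p;\Z/m_0)$ with $\mu_{m_0}$, whence
$\sigma_{\theta_2}(\beta')=-\sigma_{\theta_1}(\beta')$ over $\Qb_p$. As $j$ is
odd, the $j$-th powers are opposite generators of a cyclic group of order
$m_0>2$, and hence are distinct. By \eqref{eq:suslin}, the map
$K_{2j}(\Qb_p;\Z/m_0)\to K_{2j}(\Qb_p;\Z/m)$ is injective. We can therefore write
\[
 \sigma_\theta(b)=n_\theta\beta_j\quad\text{in }K_{2j}(\Qb_p;\Z/m),\qquad
 n_{\theta_1}\not\equiv n_{\theta_2}\pmod m ,
\]
where $\beta_j$ is the mod-$m$ class of Section~\ref{sec:detection}.

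Choose $L$ so large that it contains $\mu_m$ and these equalities hold over $L$.
Let $\fz\in Z_q(T_L)$ have component $n_\theta\{s_1,\dots,s_q\}$ at $P_\theta$ and
zero elsewhere. Lemma~\ref{lem:split} gives $g^*a_q(b)=[\fz]\beta_j$. Since
$\lambda([\fz])=\sum n_\theta\epsilon_\theta\notin m\Lambda$, we have
$[\fz]\notin mK_q(T_L)$. Lemma~\ref{lem:curve}(ii) shows that $g^*a_q(b)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ring-theoretic assertions were checked at the start of this section.

(a) Write $n=2j-1+q$ with $j\ge2$ and $q\in\{0,1\}$. The field $\Q_p$ contains
infinitely many imaginary quadratic fields. It therefore contains totally
imaginary number fields $M_0$ of arbitrarily large degree $d$. By (D4), the
groups $K_{2j-1}(M_0)$ and $K_{2j-1}(M)$ then have ranks $d/2$ and
$(d/2)\deg f$. Proposition~\ref{prop:rational} shows that $J_n(A)$ has rank at
least $d/2$. Hence its rank is infinite.

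For $A_0$, write instead $n=2j-1+q$ with $j\ge2$ even and $0\le q\le3$, and take
$M_0=\Q$. Then $K_{2j-1}(\Q)_\Q=0$, whereas $K_{2j-1}(M)_\Q\ne0$ because $f$ has no
real root. So $a_q(b)$ has infinite order whenever $b\in K_{2j-1}(O_M)$ does, and
such $b$ exist. The ring $O_M=\Z_{(p)}[y]/(f)$ maps to $A_0/xA_0$. The formula
for $a_q(b)$ thus defines a class in $J_n(A_0)$, which maps to $a_q(b)$ by flat
base change.

(b) Write $n=2j+q$ with $j\ge1$ odd and $0\le q\le3$, and apply
Proposition~\ref{prop:finite}.

(c) Let $R$ be a local ring with infinite residue field. Nesterenko and Suslin
\cite[Thm.~3.25]{NS} proved that the product of units induces an isomorphism
\[
 K_n^M(R)\xrightarrow{\ \sim\ }
 \coker\bigl(H_n(\GL_{n-1}(R),\Z)\to H_n(\GL(R),\Z)\bigr).
\]
It is natural for arbitrary homomorphisms between such rings. The Hurewicz map
therefore gives a homomorphism $K_n(R)\to K_n^M(R)$ compatible with
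$A\to\Frac A$. Take $M_0=\Q$, $j=2$, $q=n-3$, and $b\in K_3(O_M)$ of infinite
order. The image of $a_q(b)$ in $K_n^M(A)$ vanishes in $K_n^M(\Frac A)$. If it
were torsion, the rational Hurewicz image of $a_q(b)$ would come from
$\GL_{n-1}(A)=\GL_{q+j}(A)$. Proposition~\ref{prop:rational} would then place $b$
in the image of $K_3(\Q)_\Q=0$, a contradiction.
\end{proof}

\section{Finite residue fields and the exact range of failure}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
In this proof $f:=y^2+p$ and $A:=\Z_p\llbracket x,y,z\rrbracket/(f-xz)$. This
ring is regular of dimension three, and $A/xA=O\llbracket z\rrbracket$ with
$O:=\Z_p[y]/(f)$. Let $\alpha^2=-p$ and $\Theta:=\{0,1\}$. For $L\ni\alpha$ put
\[
 B_L:=O_L\langle X,Y,Z\rangle/\bigl(XZ-Y(Y-1)\bigr),\qquad
 T_L:=B_L[1/p],\qquad P_\theta:=(X,Y-\theta).
\]
Since $f(\alpha-2\alpha Y)=4\alpha^2Y(Y-1)$, there is a map $g\colon A\to T_L$
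given by
\[
 x\longmapsto2\alpha X,\qquad y\longmapsto\alpha-2\alpha Y,\qquad
 z\longmapsto2\alpha Z .
\]

The ring $S:=B_L/\varpi$ is a smooth $k$-algebra and a domain, for every $p$.
One has $S[1/X]=k[X^{\pm1},Y]$, and $S/X$ is the reduced ring of two disjoint
lines. As in Lemma~\ref{lem:pic}, these lines identify $\Pic(S)$ with
$\Lambda\simeq\Z$. As in Proposition~\ref{prop:geometry}, $B_L$ is a regular
domain in which $\varpi$ is prime. We obtain a homomorphism
\[
 \Pic(T_L)\xleftarrow{\ \sim\ }\Pic(B_L)\longrightarrow\Pic(S)\simeq\Lambda .
\]
It sends the divisor $P_\theta$ to $\epsilon_\theta$, because
$B_L/P_\theta=O_L\langle Z\rangle$ is $\varpi$-torsion-free. The Kummer sequence
embeds $\Pic(T_L)/\ell$ in $H^2_\et(T_L,\mu_\ell)$. Hence the conclusions of
Corollary~\ref{cor:star} hold for $T:=\varinjlim T_L$ and $q=0$.

Define $a_0(b):=i_*(b)$, using the divisor $x=0$. We have
$T_L/X=T_L/P_0\times T_L/P_1$, and the induced maps $O\to T_L/P_\theta$ are the
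two embeddings $y\mapsto\pm\alpha$ of $O$ in $L$. The proofs of
Lemma~\ref{lem:split} and Proposition~\ref{prop:rational} now apply without
change for $q=0$. Taking $M_0\subset\Q_p$ totally imaginary of degree $d$ shows
that $J_{2j-1}(A)$ has rank at least $d/2$, for every $j\ge2$.
\end{proof}

It remains to treat $\Z/2$-coefficients, for which the sign used in
Proposition~\ref{prop:finite} is invisible. The next example adapts to the prime
$2$, and to all degrees, the idea of \cite{OAI3}: multiply a Bott class by a
uniformizer, and use residue degrees as the obstruction.

\begin{proposition}\label{prop:two}
Let $\varpi:=1+\sqrt{-1}$, let $V$ be the completion of
$\Z[\sqrt{-1},s]_{(\varpi)}$, and put
\[
 A:=V\llbracket x,y\rrbracket/(\varpi-x^2-xy-y^2).
\]
Then $A$ is regular of dimension two, and $J_n(A;\Z/2)\ne0$ for every $n\ge3$.
\end{proposition}

\begin{proof}
The equation is congruent to $\varpi$ modulo the square of the maximal ideal, so
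$A$ is regular and $T:=A[1/2]$ is a Dedekind domain. The quotient $W:=A/yA$ is a
discrete valuation ring with uniformizer $x$ and residue field $k:=\F_2(s)$.
Write $n=2j+q$ with $j\ge1$ and $q\in\{1,2\}$. Let $\fz\in Z_q(T)$ be supported at
$y=0$, with component $\{x\}$ if $q=1$ and $\{s,x\}$ if $q=2$. Let
$\rho\in K_{q-1}(k)$ be $1$ if $q=1$ and $\{s\}$ if $q=2$.

We first show that $[\fz]\notin2K_q(T)$. Put
$D:=A/\varpi=k\llbracket x,y\rrbracket/(x^2+xy+y^2)$. This is a domain with
normalization $k'\llbracket x\rrbracket$, where $k':=\F_4(s)$. Localization
sequences are compatible with finite pushforward. Hence the boundary of $[\fz]$
in $G_{q-1}(D)$ is, up to sign, the image of $\rho$ in the exact sequence
\[
 K_q(\Frac D)\longrightarrow K_{q-1}(k)\longrightarrow G_{q-1}(D)
 \longrightarrow K_{q-1}(\Frac D).
\]
For the same reason, the first arrow is the surjective residue map to
$K_{q-1}(k')$ followed by the norm. Its cokernel $\Gamma$ is $\Z/2$ if $q=1$ and
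$k^\times/N_{k'/k}(k'^\times)$ if $q=2$. In both cases $2\Gamma=0$ and $\rho$ is
nonzero in $\Gamma$; for $q=2$, note that norms have even $s$-adic valuation.
The group $K_{q-1}(\Frac D)$ has no $2$-torsion, since it is $\Z$ or the unit
group of a field of characteristic two. If the image of $\rho$ were equal to
$2w$, then $w$ would lie in $\Gamma$, and so $2w=0$. This is a contradiction, and
$[\fz]\notin2K_q(T)$ follows.

By Lemma~\ref{lem:curve}(ii), $[\fz]\beta_j\ne0$ in $K_n(T;\Z/2)$. The class
$\fz\beta_j\in K_n(\Frac W;\Z/2)$ has residue $\pm\rho\,\beta_j|_k$. The map
$\Z[\sqrt{-1}]\to k$ factors through $\F_2$, and $K_{2j}(\F_2;\Z/2)=0$ for
$j\ge1$ \cite[\S IV.1]{Weibel}. So this residue vanishes, and $\fz\beta_j$ lifts to
$K_n(W;\Z/2)$. The pushforward of a lift to $A$ vanishes on $A[1/y]$ and
restricts to $[\fz]\beta_j\ne0$ on $T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
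For $d=2$ the required examples are given by Theorem~\ref{thm:main} and
Proposition~\ref{prop:two}. For larger $d$, use
$A':=A\llbracket z_1,\dots,z_{d-2}\rrbracket$. The inclusion $A\to A'$ has a
retraction and extends to the fraction fields. It therefore embeds $J_n(A)$ in
$J_n(A')$, and likewise with finite coefficients.

Conversely, let $A$ be any regular local ring, with fraction field $F$. In
degrees $0$ and $1$ its $K$-groups are $\Z$ and $A^\times$, and its mod-$m$
groups are $\Z/m$ and $A^\times/A^{\times m}$. These inject into the
corresponding groups of $F$, the last one because $A$ is normal. In degree two,
\cite[Thm.~3.1]{Li} states that
\[
 0\longrightarrow K_2(A)\longrightarrow K_2(F)\longrightarrow
 \bigoplus_{\operatorname{ht}\mathfrak p=1}\kappa(\mathfrak p)^\times
\]
is exact. In particular $J_2(A)=0$.

Finally let $a\in J_2(A;\Z/2)$. Its Bockstein vanishes because
$A^\times\subset F^\times$. So $a$ is the reduction of some $c\in K_2(A)$, and
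$c|_F=2w$ for some $w\in K_2(F)$. All tame symbols of $w$ are $\pm1$. As $A$ is
factorial, there is $u\in F^\times$ such that $w+\{-1,u\}$ has trivial tame
symbols. This element is the image of some $c'\in K_2(A)$. Then $c-2c'$ vanishes
over $F$, so $c=2c'$ and $a=0$.
\end{proof}

\begin{remark}
For odd $p$, Theorem~\ref{thm:main}(b) includes failure with
$\Z/p$-coefficients in degree $p-1$, as anticipated in \cite[Rem.~5.2]{Feld}.
Our ring differs from the one proposed there, about which we make no claim. We
also do not decide whether $J_n(A)_\Q$ can be nonzero for a two-dimensional
regular local ring with finite residue field.
\end{remark}

\end{document}
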